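\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bV}{\mathbf V}
\newcommand{\bS}{\mathbf S}
\newcommand{\bR}{\mathbf R}
\newcommand{\bI}{\mathbf I}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{Residual-based shape reconstruction without definiteness assumptions in planar Electrical Impedance Tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
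Minimizing the linearized residual under a monotonicity constraint is known to recover the shape of an inclusion when the conductivity change has one sign and is bounded away from zero. We remove both conditions in two dimensions. The background and the true conductivity may be arbitrary bounded, uniformly positive functions. From sufficiently many, but finitely many, measurements on any boundary arc, and for small noise, two constrained least squares problems recover the outer support of the change exactly up to the pixel partition. The main step is to show that the monotonicity test is valid with no assumption on the change. It also follows that the local Neumann-to-Dirichlet operator determines a bounded measurable conductivity in every smooth planar domain.
\end{abstract}

\section{Introduction}

Electrical impedance tomography (EIT) images the interior of a conducting body from currents and voltages on its surface. In many applications a reference conductivity $\sigma_0$ is known, and one wants to locate the region where the true conductivity $\sigma$ differs from it. The usual approach is to linearize at $\sigma_0$ and minimize the residual. Harrach and Minh \cite{HM} gave this approach a rigorous basis by adding a constraint derived from the monotonicity test \cite{TR,HU}. They proved that the minimizer has the correct support up to the pixel partition, and that it is stable under noise. The idea has recently been carried over to inverse scattering \cite{GHX}.

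The theorem of \cite{HM} requires that $\sigma-\sigma_0$ has one sign, that a positive lower bound for the contrast is known, and that the constraint is computed from the whole Neumann-to-Dirichlet operator. The monotonicity test itself has been justified more widely: for indefinite piecewise analytic changes \cite{HU}, for irregular indefinite inclusions \cite{GS}, and for extreme, anisotropic and complex inclusions \cite{CDGH,GJZ}. All these results still need a sign or contrast condition near the boundary of the inclusion. The reason is that their proofs concentrate energy in a region where the change is definite. They do not apply if, for instance, $\sigma-\sigma_0$ takes both signs near every point of that boundary. The convex reformulation in \cite{H23} needs no sign condition, but it assumes that $\sigma$ is piecewise constant on a known partition.

We show that in the plane no condition of this kind is needed. Theorem~\ref{thm:test} justifies the monotonicity test for all bounded, uniformly positive $\sigma$ and $\sigma_0$, with data on any part of the boundary. Theorems~\ref{thm:main} and~\ref{thm:noise} give the corresponding residual-based method, with finitely many noisy measurements and a convergence rate. A special case of Theorem~\ref{thm:test} is uniqueness in the planar Calder\'on problem with local data for bounded measurable conductivities. This was known for full data \cite{AP}, for local data and smoother conductivities \cite{IUY}, and for bounded conductivities in simply connected domains if both the local Dirichlet-to-Neumann and the local Neumann-to-Dirichlet operator are given \cite{ALP}. To our knowledge it is new for a single local operator.

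The proof constructs a local map that transfers $\sigma_0$-solutions to $\sigma$-solutions across the boundary of the region where $\sigma=\sigma_0$. An exterior cap and a local transfer near a touching point are also used in the recent work \cite{OAI1} on smooth metrics in dimension $n\ge3$, where the transfer comes from a mixed Green kernel. We obtain ours from quantitative Runge approximation in the manner of \cite{RS}. The main new step is that the transfer preserves the absence of zeros. As the Gleason--Kahane--\.Zelazko theorem \cite{KZ} suggests, this forces it to be trivial. To prove that, we use the exponentially growing solutions of Astala and P\"aiv\"arinta \cite{AP} and adapt their final topological argument.

Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:theo} states the results and derives the reconstruction theorems from the monotonicity test. The test is proved in Section~\ref{sec:proof}, and Section~\ref{sec:con} discusses what remains open.

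\section{Preliminaries and notations}\label{sec:pre}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, not necessarily simply connected, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. We write $L^\infty_+$ for the bounded real functions with positive essential infimum, $L^2_\diamond(\Gamma)$ for the real $L^2$-functions on $\Gamma$ with mean zero, and $\|\cdot\|_Z$ for the norm of $L^2(Z)$. For $\sigma\in L^\infty_+(\Omega)$ and $g\in L^2_\diamond(\Gamma)$, the potential $u^\sigma_g\in H^1(\Omega)/\R$ is defined by
\[
\int_\Omega\sigma\nabla u^\sigma_g\cdot\nabla\varphi=\int_\Gamma g\varphi\qquad\text{for all }\varphi\in H^1(\Omega).
\]
The local Neumann-to-Dirichlet operator $\Lambda(\sigma)$ is the self-adjoint operator on $L^2_\diamond(\Gamma)$ with $\langle g',\Lambda(\sigma)g\rangle=\int_\Gamma g'u^\sigma_g$.

From now on $\sigma_0,\sigma\in L^\infty_+(\Omega)$ are arbitrary, and $u^0_g:=u^{\sigma_0}_g$. We put
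\[
V:=\Lambda(\sigma_0)-\Lambda(\sigma),\qquad S(\kappa):=-\Lambda'(\sigma_0)\kappa,\qquad\text{so that}\quad \langle g,S(\kappa)g\rangle=\int_\Omega\kappa|\nabla u^0_g|^2 .
\]
The linearized residual is $S(\kappa)-V$. Inequalities between operators or matrices are meant in the sense of quadratic forms. The monotonicity relation \cite[Lemma 3.1]{HU}, which holds in the same way for currents supported on $\Gamma$, reads
\begin{equation}\label{mono}
S\Big(\frac{\sigma_0}{\sigma}(\sigma-\sigma_0)\Big)\le V\le S(\sigma-\sigma_0).
\end{equation}
Our only a priori information is a number $a$ with
\[
a>a_0:=\operatorname{ess\,sup}\,\max\Big\{\sigma-\sigma_0,\ \frac{\sigma_0}{\sigma}(\sigma_0-\sigma)\Big\}.
\]
Any positive lower and upper bounds for $\sigma$ provide such a number. By \eqref{mono},
\begin{equation}\label{easy}
\pm V\le a_0S(\chi_D)\qquad\text{if $\sigma=\sigma_0$ a.e.\ outside $D$.}
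\end{equation}
An inequality with $\pm$ on one side only is required for both signs, unless the sign also appears as an index.

\section{Theoretical results}\label{sec:theo}

The constraint of \cite{HM} cannot be used for indefinite changes. Let $\Omega$ be the unit disc, $\Gamma=\partial\Omega$, $\sigma_0=1$ and $0<r<1$. Let $\sigma$ equal $5/2$ for $|x|<r/\sqrt2$, $1/2$ for $r/\sqrt2<|x|<r$, and $1$ elsewhere. For the current $g=x_1$, the potential in these three regions is $x_1/2$, $(3-r^2/|x|^2)x_1/2$ and $x_1$. Hence $Vg=0$, and the test $\alpha S(\chi_P)\le|V|$ of \cite{HM} fails for every pixel $P$ and every $\alpha>0$. We therefore test from the outside.

\subsection{The monotonicity test}

We call an open set $O\subseteq\Omega$ \emph{accessible} if it is connected and contains $\Omega\cap B$ for some open disc $B$ centered at a point of $\Gamma$.

\begin{thm}\label{thm:test}
Let $\sigma_0,\sigma\in L^\infty_+(\Omega)$, and let $O$ be accessible. The following statements are equivalent:
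\begin{itemize}
\item[(a)] $\sigma=\sigma_0$ a.e.\ in $O$;
\item[(b)] $\pm V\le aS(\chi_{\Omega\setminus O})$;
\item[(c)] $\pm V\le\alpha S(\chi_{\Omega\setminus O})$ for some $\alpha\geq0$.
\end{itemize}
\end{thm}

By \eqref{easy}, (a) implies (b), and (b) implies (c). The implication from (c) to (a) is proved in Section~\ref{sec:proof}. The choice $O=\Omega$ gives the following uniqueness result.

\begin{cor}
If $\sigma_0,\sigma\in L^\infty_+(\Omega)$ have the same local Neumann-to-Dirichlet operator on $\Gamma$, then $\sigma=\sigma_0$ a.e.\ in $\Omega$.
\end{cor}

\begin{remark}\label{rem:3d}
The preprint \cite{OAI2} constructs two different conductivities in $L^\infty_+$ on a ball in $\R^3$ with the same boundary measurements. For this pair (c) holds with $O=\Omega$ and (a) fails. So Theorem~\ref{thm:test} has no analogue in three dimensions without further hypotheses. We do not use this fact.
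\end{remark}

\subsection{Minimizing the residual}

Let $P_1,\dots,P_M\subset\Omega$ be disjoint domains, the pixels, whose closures cover $\Omega$ and whose boundaries have measure zero. Put $\chi_k:=\chi_{P_k}$, and let $O_{kl}$ be the interior of $\Omega\cap(\overline{P_k}\cup\overline{P_l})$. A \emph{chain} is a sequence of indices $k_1,\dots,k_m$ such that $O_{k_1k_1}$ is accessible and each $O_{k_ik_{i+1}}$ is connected. The union of these sets is accessible. It agrees with the union of the pixels of the chain up to a null set, and we call it the open set of the chain. An index set $J$ is \emph{reachable} if each of its elements ends a chain contained in $J$. We assume that $\{1,\dots,M\}$ is reachable, as it is for a triangulation.

For $\kappa\in L^\infty(\Omega)$, let $J(\kappa)$ be the largest reachable set of pixels on which $\kappa$ vanishes a.e. The \emph{outer pixel support}
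\[
\out\kappa:=\bigcup_{k\notin J(\kappa)}\overline{P_k}
\]
consists of the pixels on which $\kappa$ does not vanish and of those which they cut off from $\Gamma$.

Fix an orthonormal basis $g_1,g_2,\dots$ of $L^2_\diamond(\Gamma)$. Let $\bV$ and $\bS(\kappa)$ be the $N\times N$ matrices of $V$ and $S(\kappa)$ with respect to $g_1,\dots,g_N$, and let $\bS_k:=\bS(\chi_k)$. The data are a symmetric matrix $\bV^\delta$ with $\|\bV^\delta-\bV\|\le\delta$ in the spectral norm. Exact data correspond to $\delta=0$. The residual matrix is
\[
\bR^\delta(\kappa):=\bS(\kappa)-\bV^\delta .
\]

\subsubsection*{The constraint}

We say that an index set $J$ \emph{passes the test} if
\begin{equation}\label{test}
\pm\bV^\delta\le a\sum_{k\notin J}\bS_k+\delta\bI .
\end{equation}
As in the peeling algorithm of \cite{GS}, we start from $J=\emptyset$ and add one index at a time, as long as this is possible with $J$ remaining reachable and passing the test. An index that is rejected by the test is also rejected for every larger $J$, so at most $M$ tests are needed. We set $\beta_k:=0$ if $k$ belongs to the final set, and $\beta_k:=a$ otherwise. The two admissible sets are
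\[
\mathcal A^\delta_\pm:=\Big\{\kappa=\sum_{k=1}^Ma_k\chi_k\ :\ |a_k|\le\beta_k,\quad\pm\bR^\delta(\kappa)\ge-\delta\bI\Big\}.
\]
They are compact and convex, and they contain $\pm\sum_k\beta_k\chi_k$, respectively. Our main result concerns the best linearized fits of the data from above and from below.

\begin{thm}\label{thm:main}
Let $\sigma_0,\sigma\in L^\infty_+(\Omega)$. There are $N_0$ and $\delta_0>0$ such that the following holds for all $N\ge N_0$ and $0\le\delta\le\delta_0$.
\begin{itemize}
\item[(i)] Each of the two convex problems
\begin{equation}\label{min}
\min_{\kappa\in\mathcal A^\delta_\pm}\|\bR^\delta(\kappa)\|_F
\end{equation}
has a unique minimizer $\hat\kappa^\delta_\pm$. Here $\|\cdot\|_F$ is the Frobenius norm.
\item[(ii)] $\out\big(|\hat\kappa^\delta_+|+|\hat\kappa^\delta_-|\big)=\out(\sigma-\sigma_0)$.
\end{itemize}
\end{thm}

\begin{remark}
\begin{itemize}
\item[(i)] The change $\sigma-\sigma_0$ need not be aligned with the pixels, and it may reach $\partial\Omega$.
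\item[(ii)] As in \cite{HM}, the shape information enters through the constraint. There one obtains the pixels contained in the inclusion, while here one obtains the pixels that cover it.
\item[(iii)] The constraint only uses the measured matrix, so $N$ must be large enough. The inclusion in the example above is invisible to the currents $x_1$ and $x_2$.
\end{itemize}
\end{remark}

The proof uses two lemmas. We write $J^*:=J(\sigma-\sigma_0)$.

\begin{lemma}\label{le:pass}
For all large $N$ and all small $\delta$, with thresholds independent of each other, a reachable set $J$ passes the test if and only if $J\subseteq J^*$. In particular, $\beta_k=0$ if and only if $k\in J^*$.
\end{lemma}

\begin{proof}
Subsets of $J^*$ pass by \eqref{easy}. If $J$ is reachable and not contained in $J^*$, then $J$ contains a chain on whose open set $O$ the function $\sigma-\sigma_0$ does not vanish a.e. By Theorem~\ref{thm:test} there is a unit vector $g$ with
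\[
\eta:=|\langle g,Vg\rangle|-a\sum_{k\notin J}\langle g,S(\chi_k)g\rangle>0 .
\]
By density we can take $g$ in the span of $g_1,\dots,g_{N_J}$ for some $N_J$. Then \eqref{test} fails whenever $N\ge N_J$ and $2\delta<\eta$. There are finitely many sets $J$, so the first claim follows. Every reachable proper subset of $J^*$ can be enlarged by one element of $J^*$ and stay reachable. Hence the algorithm ends with $J^*$.
\end{proof}

\begin{lemma}\label{le:indep}
The matrices $\bS_k$ are positive definite. For large $N$ they are linearly independent.
\end{lemma}

\begin{proof}
Definiteness follows from unique continuation, see (Q1) below. Suppose that $S(\kappa)=0$ for some $\kappa=\sum a_k\chi_k\ne0$. Take a shortest chain that ends at an index $k$ with $a_k\ne0$, and let $O$ be its open set. Then $|a_k|S(\chi_k)\le\|\kappa\|_\infty S(\chi_{\Omega\setminus O})$. By \eqref{mono}, the conductivity $\sigma_0+\chi_k$ then satisfies (c) in Theorem~\ref{thm:test}. It violates (a), which is a contradiction. So the kernels of the maps $(a_k)\mapsto\sum a_k\bS_k$, which decrease with $N$, have trivial intersection. They are therefore trivial for large $N$.
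\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\bf (i)} By Lemma~\ref{le:indep}, $\|\bR^\delta(\kappa)\|_F^2$ is a strictly convex quadratic function of $(a_k)$. The admissible sets are nonempty, compact and convex.

{\bf (ii)} Let $J:=J(|\hat\kappa^\delta_+|+|\hat\kappa^\delta_-|)$. Both minimizers vanish on the pixels in $J^*$ by Lemma~\ref{le:pass}, so $J^*\subseteq J$. On the other hand,
\[
-a\sum_{k\notin J}\bS_k-\delta\bI\le\bS(\hat\kappa^\delta_-)-\delta\bI\le\bV^\delta\le\bS(\hat\kappa^\delta_+)+\delta\bI\le a\sum_{k\notin J}\bS_k+\delta\bI .
\]
Thus $J$ passes the test, and $J\subseteq J^*$.
\end{proof}

\subsection{Convergence for noisy data}

By Theorem~\ref{thm:main}, small noise does not affect the reconstructed shape. The minimizers themselves converge with a rate.

\begin{thm}\label{thm:noise}
For every $N\ge N_0$ there is a constant $C$ such that $\|\hat\kappa^\delta_\pm-\hat\kappa^0_\pm\|_\infty\le C\sqrt\delta$ for $0\le\delta\le\delta_0$.
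\end{thm}

\begin{proof}
We treat the sign $+$, and the other one is symmetric. The $\beta_k$ do not depend on $\delta$, and we may assume that they are not all zero. Put $\kappa^*:=\sum\beta_k\chi_k$. By \eqref{easy} and Lemma~\ref{le:indep},
\[
\bR^0(\kappa^*)\ge(a-a_0)\sum_{k\notin J^*}\bS_k\ge c\bI\qquad\text{for some }c>0.
\]
Since $\bR^0(\hat\kappa^\delta_+)\ge-2\delta\bI$, the function $\kappa':=(1-t)\hat\kappa^\delta_++t\kappa^*$ with $t=2\delta/(c+2\delta)$ lies in $\mathcal A^0_+$. Moreover $\mathcal A^0_+\subseteq\mathcal A^\delta_+$. Hence
\[
\|\bR^0(\kappa')\|_F^2\le\|\bR^\delta(\hat\kappa^\delta_+)\|_F^2+C\delta\le\|\bR^\delta(\hat\kappa^0_+)\|_F^2+C\delta\le\|\bR^0(\hat\kappa^0_+)\|_F^2+C'\delta .
\]
Strong convexity and the minimality of $\hat\kappa^0_+$ give $\|\kappa'-\hat\kappa^0_+\|_\infty^2\le C''\delta$. Finally $\|\kappa'-\hat\kappa^\delta_+\|_\infty\le2at$.
\end{proof}

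\section{Proof of the monotonicity test}\label{sec:proof}

\subsection{Tools from complex analysis}

We identify $\R^2$ with $\C$. Vector fields are then complex valued functions, and $x\cdot y=\re(x\bar y)$. By $B_r$ we denote the open disc of radius $r$ about $0$. Fix $\lambda<1$ that bounds the moduli of $\mu:=(1-\sigma)/(1+\sigma)$ and $\mu_0:=(1-\sigma_0)/(1+\sigma_0)$.

Let $\nu$ be a measurable complex function with $|\nu|\le\lambda$, and let $\gamma:=(1-\nu)/(1+\nu)$. We call $f=u+iu^*\in H^1_{\rm loc}$ \emph{$\gamma$-analytic} if
\[
\db f=\nu\,\overline{\partial f},\qquad\text{or equivalently}\qquad\nabla u^*=i\gamma\nabla u .
\]
These functions form a real vector space that contains the constants. The real part is \emph{$\gamma$-harmonic}, that is, $\nabla\cdot(\gamma\nabla u)=0$. On a disc, every $\gamma$-harmonic function is such a real part. A $\gamma$-analytic function is \emph{quasiregular}, by which we mean $|\db f|\le\lambda|\partial f|$. We use the following standard facts, see \cite{AIM}. They hold for some $p>2$ depending on $\lambda$, and the constants depend only on $\lambda$ and the sets involved.

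\begin{itemize}
\item[(Q1)] A quasiregular map is a holomorphic function composed with a quasiconformal homeomorphism. It lies in $W^{1,p}_{\rm loc}$ and is differentiable a.e. If it is not constant, its zeros are isolated and have positive index, and $\partial f\ne0$ a.e. In particular, unique continuation, the argument principle and Hurwitz's theorem hold. If a sequence of quasiregular maps on a domain is bounded at one point and has real parts locally uniformly bounded above, then a subsequence converges locally uniformly to a quasiregular map.
\item[(Q2)] Let $f$ be $\gamma$-analytic in a domain $W$, and let $Z\subset W$ be compact. Then the oscillation and a H\"older seminorm of $f$ on $Z$ are at most $C\|\nabla u\|_W$. Moreover, $\|\nabla f\|_Z$ is bounded by $C\sup_W|u|$ and by $C\sup_W|u^*|$.
\item[(Q3)] Let $\nu$ and $h\in L^p$ vanish outside a fixed disc. Each of the equations $\db d-\nu\,\partial d=h$ and $\db d-\nu\,\overline{\partial d}=h$ has a unique solution $d\in W^{1,p}_{\rm loc}(\C)$ that tends to $0$ at infinity. It satisfies $\|d\|_\infty\le C\|h\|_{L^p}$ and depends continuously, in the supremum norm, on $(\nu,h)\in L^\infty\times L^p$.
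\item[(Q4)] Let $W$ be a domain, $B\subset W$ a disc and $Z\subset W$ compact. There is $\theta\in(0,1)$ such that $\|\nabla u\|_Z\le C\|\nabla u\|_B^\theta\|\nabla u\|_W^{1-\theta}$ for all $\gamma$-harmonic $u$ in $W$.
\end{itemize}

The last estimate is the usual propagation of smallness, cf.\ \cite{ARRV}. It follows from the factorization in (Q1), Mori's theorem, Hadamard's three circles theorem and (Q2), applied along a chain of discs.

We will work with the sectors
\[
\Sigma_j:=\{z\ne0:|\arg z|<j/6\}\quad(j=1,\dots,6),\qquad\Sigma:=\Sigma_6 .
\]
By scaling, (Q4) gives $\|\nabla u\|_{B_{r/2}}\le C\|\nabla u\|_{\Sigma\cap B_r}^{\theta_0}\|\nabla u\|_{B_r}^{1-\theta_0}$ with $C$ and $\theta_0$ independent of $r$. Applying this $n$ times yields the exponent $1-(1-\theta_0)^n$. Thus, for \emph{every} $\theta<1$ there are $n$ and $C$ such that
\begin{equation}\label{sector}
\|\nabla u\|_{B_{2^{-n}r}}\le C\|\nabla u\|^\theta_{\Sigma\cap B_r}\|\nabla u\|^{1-\theta}_{B_r}\qquad\text{for all $\gamma$-harmonic $u$ in $B_r$.}
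\end{equation}

The next lemma is the classical similarity principle.

\begin{lemma}\label{le:sim}
Let $d\in W^{1,p}_{\rm loc}(W)$ satisfy $|\db d|\le\lambda|\partial d|+b|d|+h$ with nonnegative $b,h\in L^p(W)$.
\begin{itemize}
\item[(i)] If $W$ is a disc, $h=0$ and $d\not\equiv0$, then the zeros of $d$ are isolated and have positive index.
\item[(ii)] If $W=\C$, $\db d=0$ outside a fixed disc and $d\to0$ at infinity, then $\|d\|_\infty\le C\|h\|_{L^p}$. Here $C$ depends only on $\lambda$, the disc and a bound for $\|b\|_{L^p}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\db d=\nu\,\partial d+b'd+h'$ with $|\nu|\le\lambda$, $|b'|\le b$ and $|h'|\le h$, where all three vanish outside the disc. Solve $\db\eta-\nu\,\partial\eta=b'$ by (Q3). Then $(\db-\nu\partial)(e^{-\eta}d)=e^{-\eta}h'$. Now (i) follows from (Q1), and (ii) from (Q3).
\end{proof}

A function $e^\phi$ is $\sigma$-analytic if and only if $\db\phi=\mu e^{\bar\phi-\phi}\,\overline{\partial\phi}$. In particular, $\phi$ is then quasiregular. If $\phi_1$ and $\phi_2$ both solve this equation, then $d=\phi_1-\phi_2$ satisfies
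\begin{equation}\label{logdiff}
|\db d|\le\lambda|\partial d|+2|\partial\phi_2||d| .
\end{equation}

We also need the following results of Astala and P\"aiv\"arinta \cite[Sections 4--7]{AP}. Let $\sigma\in L^\infty_+(\C)$ equal $1$ outside $B_1$. For $c,\xi\in\C$ there is a unique $\sigma$-analytic function $f_c(\cdot,\xi)$ on $\C$ with $e^{-i\xi z}f_c(z,\xi)\to c$ as $z\to\infty$. It is real-linear in $c$ and has these properties.
\begin{itemize}
\item[(AP1)] For $c\ne0$ we have $f_c=c\exp(i\xi z+\eta_c(z,\xi))$, where $\eta_c$ is continuous on $\C^2$, $\eta_c(\cdot,0)=0$, and $\sup_{z,c}|\eta_c(z,\xi)|=o(|\xi|)$ as $\xi\to\infty$.
\item[(AP2)] For $\omega\in\{1,-i\}$, the function $U:=\re(\omega f_1)+i\re(\omega f_{-i})$ solves $\partial_{\bar\xi}U=\tau(\xi)\overline U$, where $\tau$ is bounded and independent of $z$.
\end{itemize}
In the notation of \cite{AP}, $f_c$ is $cf_{(\bar c/c)\mu}$, the growth estimate is Theorem 7.2, the two functions $U$ are $u_1$ and $u_2$ up to sign, and $\tau=-i\tau_\mu$.

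\subsection{Two approximation lemmas}

Let $G$ be a bounded Lipschitz domain. For a vector field $s\in L^2(G)$ let $\Pi_\gamma s:=\nabla u$, where $u\in H^1(G)/\R$ solves
\[
\int_G\gamma\nabla u\cdot\nabla\varphi=\int_Gs\cdot\nabla\varphi\qquad\text{for all }\varphi\in H^1(G).
\]
The operator $\Pi_\gamma$ is bounded in terms of $\lambda$, depends continuously on $\gamma\in L^\infty$, and has adjoint $\Pi_{\bar\gamma}$. Fields defined on a subset of $G$ are extended by zero. If $\zeta\in C_c^\infty(G)$ and $u+iu^*$ is $\gamma$-analytic near $\supp\zeta$, then
\begin{equation}\label{cut}
\nabla(\zeta u)=\Pi_\gamma\big[(\gamma u+iu^*)\nabla\zeta\big].
\end{equation}
Indeed, $\gamma\nabla(\zeta u)=(\gamma u+iu^*)\nabla\zeta-i\nabla(\zeta u^*)$, and the last field is orthogonal to all gradients.

The first lemma is a quantitative Runge theorem, proved by duality as in \cite{RS}.

\begin{lemma}\label{le:runge}
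Let $W\subset G$ be a domain, $B\subset W$ a disc and $Z\subset W$ compact. There are $C,m>0$, depending only on $\lambda$ and these sets, such that for all $\eps\in(0,1)$ and $s_0\in L^2(Z)$ there is $s\in L^2(B)$ with
\[
\|\Pi_\gamma s-\Pi_\gamma s_0\|_{G\setminus W}\le\eps\|s_0\|,\qquad\|s\|\le C\eps^{-m}\|s_0\| .
\]
For fixed $\eps$, the field $s$ can be chosen to depend continuously on $(\gamma,s_0)\in L^\infty\times L^2$.
\end{lemma}

\begin{proof}
Define $L:L^2(B)\to L^2(G\setminus W)$ by restricting $\Pi_\gamma$, and let $y:=(\Pi_\gamma s_0)|_{G\setminus W}$. For $\eta>0$ put $q:=(LL^*+\eta)^{-1}y$ and $s:=L^*q=(\Pi_{\bar\gamma}q)|_B$. Then $y-Ls=\eta q$. In $W$, the field $\Pi_{\bar\gamma}q$ is the gradient of a $\bar\gamma$-harmonic function. So (Q4) gives
\[
\|s\|^2+\eta\|q\|^2=\langle y,q\rangle=\int_Zs_0\cdot\Pi_{\bar\gamma}q\le C\|s_0\|\|s\|^\theta\|q\|^{1-\theta}\le C\eta^{\frac{\theta-1}2}\|s_0\|\big(\|s\|^2+\eta\|q\|^2\big)^{1/2}.
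\]
Hence $\|s\|\le C\eta^{(\theta-1)/2}\|s_0\|$ and $\|y-Ls\|\le C\eta^{\theta/2}\|s_0\|$. Choose $\eta$ with $C\eta^{\theta/2}=\eps$. The continuity is clear from the formula for $s$.
\end{proof}

The second lemma is a Runge theorem for functions without zeros. We freeze the nonlinearity and apply a fixed point theorem, as is done in approximate controllability \cite{FPZ}. Given $0<6t<R$, we define the keyhole regions
\[
Q_j:=B_{jt}\cup\Sigma_j,\qquad\text{and}\qquad Y:=\overline{B_{2R}}\setminus Q_2 .
\]

\begin{lemma}\label{le:zf}
Let $F$ be $\sigma_0$-analytic and without zeros in $B_{2R}$. There are $\phi_j\in C(\overline{B_{2R}})$ such that $F_j:=e^{\phi_j}$ is $\sigma_0$-analytic in $B_{2R}$, $F_j\to F$ uniformly on $B_{t/2}$, and $\osc_Y\phi_j\to0$.
\end{lemma}

\begin{proof}
Write $F=e^\Phi$ and $r:=t/2$. Fix $\eps\in(0,t/8)$, and put $B':=B_{r+3\eps}$. For $\psi\in C(\overline{B_{2R}})$ let $\nu_\psi:=\mu_0e^{\bar\psi-\psi}$ in $B_{2R}$ and $\nu_\psi:=0$ elsewhere, and let $\gamma_\psi$ be the corresponding coefficient. Define $\nu_\Phi$ on $B'$ in the same way.

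{\bf Step 1:} The frozen problem. By (Q3), let $d$ solve
\begin{equation}\label{deq}
\db d-\chi_{B'}\nu_\psi\overline{\partial d}=\chi_{B'}(\nu_\psi-\nu_\Phi)\overline{\partial\Phi},\qquad d(\infty)=0 .
\end{equation}
Then $w:=\Phi+d$ is $\gamma_\psi$-analytic in $B'$ and bounded there uniformly in $\psi$.

Take $G:=B_{6R}$ and $Y':=\overline{B_{3R}}\setminus Q_1$. The set $W:=G\setminus(Y'\cup\overline{B_{r+\eps}})$ is connected, and $Y$ lies in the connected interior of $Y'$. Choose $\zeta\in C_c^\infty(B')$ with $\zeta=1$ on $B_{r+2\eps}$. By \eqref{cut}, $\nabla(\zeta\re w)=\Pi_{\gamma_\psi}s_0$, where $s_0$ is bounded uniformly in $\psi$ and supported in a fixed compact subset of $W$. Lemma~\ref{le:runge} provides a source $s$ in a fixed disc in $G\setminus\overline{B_{4R}}$. Let $\phi$ be the $\gamma_\psi$-analytic function in $B_{4R}$ with $\nabla\re\phi=\Pi_{\gamma_\psi}s$ and $\phi(0)=w(0)$. We choose the accuracy in Lemma~\ref{le:runge} small enough, depending on $\eps$ but not on $\psi$. Then (Q2) gives
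\begin{equation}\label{approx}
|\phi-w|\le\eps\ \text{ on }B_r,\qquad\osc_Y\phi\le\eps .
\end{equation}

{\bf Step 2:} A fixed point. By (Q2), the map $\psi\mapsto\phi|_{\overline{B_{2R}}}$ takes values in a fixed compact subset of $C(\overline{B_{2R}})$. The number $\phi(0)$ and the gradient $\nabla\phi\in L^2(B_{4R})$ depend continuously on $\psi$, so the map is continuous. By Schauder's theorem it has a fixed point $\psi=\phi$. For this fixed point, $e^\phi$ is $\sigma_0$-analytic in $B_{2R}$.

{\bf Step 3:} Convergence. On $B_r$ we have $|\nu_\phi-\nu_\Phi|\le2|\phi-\Phi|\le2|d|+2\eps$. Therefore \eqref{deq} implies
\[
|\db d|\le\lambda|\partial d|+2\chi_{B'}|\partial\Phi||d|+h,\qquad h:=2|\partial\Phi|\big(\eps\chi_{B_r}+\chi_{B'\setminus B_r}\big).
\]
As $\eps\to0$ we have $\|h\|_{L^p}\to0$, and so $\|d\|_\infty\to0$ by Lemma~\ref{le:sim}(ii). Together with \eqref{approx}, this proves the lemma.
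\end{proof}

\subsection{Transfer of solutions}

For the rest of this section we assume (c), and we put $D:=\Omega\setminus O$. Choose a disc $B^\sharp$ centered on $\Gamma$ and so small that $\Omega\cap B^\sharp\subset O$, that $\partial\Omega\cap\overline{B^\sharp}\subset\Gamma$, that the cap $K:=B^\sharp\setminus\overline\Omega$ is connected, and that $G:=\Omega\cup B^\sharp$ is a Lipschitz domain. Extend $\sigma$ and $\sigma_0$ by $1$ to $G$. We write $\Pi:=\Pi_\sigma$ and $\Pi_0:=\Pi_{\sigma_0}$, and both are self-adjoint.

Let $\hat O:=O\cup B^\sharp=G\setminus D$. Consider the open set of all points of $\hat O$ near which $\sigma=\sigma_0$ a.e., and let $E$ be its component containing $K$. We have to show that $E=\hat O$. The hypothesis (c) is used only in the following lemma.

\begin{lemma}\label{le:twin}
For every $s\in L^2(E)$ there is $q\in L^2(D)$ such that
\[
\Pi s=\Pi_0s+\Pi_0q\ \text{ in }E,\qquad\|q\|\le C\|\Pi_0s\|_D,
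\]
with $C$ independent of $s$.
\end{lemma}

\begin{proof}
{\bf Step 1:} We show that
\begin{equation}\label{bil}
\Big|\int s'\cdot(\Pi-\Pi_0)s\Big|\le C\|\Pi_0s\|_D\|\Pi_0s'\|_D
\end{equation}
for all $s,s'\in L^2(K)$. Polarization of (c) gives
\begin{equation}\label{pol}
|\langle g',Vg\rangle|\le\alpha\|\nabla u^0_g\|_D\|\nabla u^0_{g'}\|_D .
\end{equation}
By continuity, the potentials, the bilinear forms and \eqref{pol} extend to the closure $X$ of $L^2_\diamond(\Gamma)$ in the dual of $H^1(\Omega)/\R$. On $X$, the form $\langle g,\Lambda(\sigma)g\rangle$ is comparable to $\|g\|_X^2$. By the Hahn--Banach theorem, $X$ contains every functional that vanishes on the functions which are constant on $\Gamma$.

Let $\nabla u=\Pi s$ and $\nabla u_0=\Pi_0s$. Define $g(\varphi):=\int_\Omega\sigma\nabla u\cdot\nabla\varphi$ and $g_0(\varphi):=\int_\Omega\sigma_0\nabla u_0\cdot\nabla\varphi$. A function that is constant on $\Gamma$ extends by this constant to $H^1(G)$. Hence $g,g_0\in X$, and in $\Omega$ we have $u=u^\sigma_g$ and $u_0=u^0_{g_0}$. Put $e:=g-g_0$. Testing both equations with $u-u_0$ and subtracting, we find
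\[
0=\|\nabla(u-u_0)\|_K^2+e(u-u_0)=\|\nabla(u-u_0)\|^2_K+\langle e,\Lambda(\sigma)e\rangle-\langle e,Vg_0\rangle .
\]
With \eqref{pol} this yields $\|e\|_X\le C\|\Pi_0s\|_D$, and therefore $\|\nabla u^0_g\|_D\le C\|\Pi_0s\|_D$. If $u_0'$ and $g_0'$ are defined from $s'$ in the same way, then
\[
\int s'\cdot(\Pi_0-\Pi)s=\int_\Omega(\sigma-\sigma_0)\nabla u\cdot\nabla u_0'=g(u_0')-g_0'(u)=\langle g_0',Vg\rangle .
\]
So \eqref{bil} follows from \eqref{pol}.

{\bf Step 2:} Suppose that $s\in L^2(E)$ satisfies \eqref{bil} for all $s'\in L^2(K)$. By the Riesz representation theorem there is $q\in L^2(D)$ with the stated bound and
\[
\int s'\cdot(\Pi-\Pi_0)s=\int q\cdot\Pi_0s'=\int s'\cdot\Pi_0q\qquad\text{for all }s'\in L^2(K).
\]
Thus $\Pi s-\Pi_0s-\Pi_0q$ vanishes in $K$. In $E$ it is the gradient of a $\sigma_0$-harmonic function, so it vanishes in $E$. By Step 1, the lemma holds for sources in $K$.

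{\bf Step 3:} Let $s\in L^2(E)$ and $s'\in L^2(K)$, and let $q'$ belong to $s'$. Then
\[
\int s'\cdot(\Pi-\Pi_0)s=\int s\cdot\Pi_0q'=\int q'\cdot\Pi_0s .
\]
So \eqref{bil} holds, and Step 2 applies to $s$.
\end{proof}

Assume from now on that $E\ne\hat O$. Since $\hat O$ is connected, it contains a point of $\partial E$. The largest disc in $E$ about a nearby point of $E$ touches $\partial E$ at a point of $\hat O$. After a rigid motion, the touching point is $0$ and the center of the disc lies on the positive real axis. We choose $R<1/2$ and a disc $B_*$ with
\[
\overline{B_{2R}}\subset\hat O,\qquad\Sigma\cap B_{2R}\subset E,\qquad B_*\subset E\setminus\overline{B_{2R}} .
\]
We will show that $\sigma=\sigma_0$ a.e.\ near $0$, which contradicts $0\in\partial E$.

\begin{lemma}\label{le:transfer}
For every $r\in(0,R]$ there are $r'\in(0,r/2]$ and $C$ with the following property. For each $\sigma_0$-analytic $F\in H^1(B_r)$ there is a unique $\sigma$-analytic function $TF$ in $B_{r'}$ with
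\[
TF=F\ \text{ in }\Sigma\cap B_{r'},
\]
and $\|\nabla TF\|_{B_{r'}}\le C\|\nabla F\|_{B_r}$. The same holds with $\sigma$ and $\sigma_0$ interchanged.
\end{lemma}

\begin{proof}
Uniqueness follows from (Q1). Normalize $F(0)=0$ and $\|\nabla F\|_{B_r}=1$, and let $u:=\re F$. We apply \eqref{cut} with $\zeta\in C_c^\infty(B_r)$ equal to $1$ on $B_{2r/3}$, and then Lemma~\ref{le:runge} with the domain $W=\hat O\setminus\overline{B_{r/2}}$. This gives $s_j\in L^2(B_*)$ with
\[
\|\Pi_0s_j-\nabla u\|_{B_{r/2}}+\|\Pi_0s_j\|_D\le C2^{-j},\qquad\|s_j\|\le C2^{mj}.
\]
By Lemma~\ref{le:twin}, $\|\Pi s_j-\nabla u\|_{\Sigma\cap B_{r/2}}\le C2^{-j}$. The field $\Pi s_{j+1}-\Pi s_j$ is the gradient of a $\sigma$-harmonic function in $B_{r/2}$. Its norm is at most $C2^{mj}$ on this disc and at most $C2^{-j}$ on the sector. Choose $\theta<1$ with $\theta>m(1-\theta)$. By \eqref{sector}, these fields are summable in $L^2(B_{r'})$ for some $r'$ independent of $F$. So $\Pi s_j$ converges there to the gradient of a $\sigma$-harmonic function. The limit has norm at most $C$ and equals $\nabla u$ in the sector. Since $\sigma=\sigma_0$ in the connected set $\Sigma\cap B_{r'}$, adding a conjugate function and a constant gives $TF$.

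If $F$ is $\sigma$-analytic, choose $s_j$ with $\|\Pi s_j-\nabla u\|_{B_{r/2}}\le C2^{-j}$ and $\|s_j\|\le C2^{mj}$. Let $q_j$ be given by Lemma~\ref{le:twin}. The same argument applies to the fields $\Pi_0s_j+\Pi_0q_j$, which equal $\Pi s_j$ in the sector.
\end{proof}

By uniqueness, $T$ is real-linear, fixes constants and commutes with restriction to smaller discs. In particular $\re TF$ depends only on $u=\re F$, and we denote it by $Tu$. Likewise $\im TF$ depends only on $\im F$. With the notation $r\mapsto r'$ of the lemma, we fix the radii
\[
2\rho:=R',\qquad 4t:=(\rho/2)',\qquad r_0:=(t/4)',
\]
where the second one refers to the transfer from $\sigma$ to $\sigma_0$. Note that $6t<\rho/2$. By (Q2) and the agreement in the sector, for every compact $Z\subset B_{r_0}$,
\begin{equation}\label{cont}
\sup_Z|\re(\omega TF)|\le C\sup_{B_{t/2}}|\re(\omega F)|,\qquad\omega\in\{1,-i\}.
\end{equation}

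The next lemma is the central step.

\begin{lemma}\label{le:nozero}
If $F$ is $\sigma_0$-analytic and has no zeros in $B_{2R}$, then $TF$ has no zeros in $B_{r_0}$.
\end{lemma}

\begin{proof}
Take $F_j$ from Lemma~\ref{le:zf}. By \eqref{cont}, $TF_j\to TF$ locally uniformly in $B_{r_0}$, and $TF\not\equiv0$. By Hurwitz's theorem it suffices to show that $TF_j$ has no zeros in $B_\rho$ for large $j$. Put
\[
H=u+iu^*:=\frac{F_j-F_j(-\rho)}{|F_j(-\rho)|},\qquad\eps:=\sup_Y|H| .
\]
Then $\eps\to0$ as $j\to\infty$. We have no control of $H$ in the keyhole $Q_2$, but we will see that $TH$ is nevertheless small away from it. All constants below are independent of $j$.

{\bf Step 1:} We represent $Tu$ by a source in $E$. Choose smooth functions $\zeta_1,\zeta_2$ with $\zeta_1=1$ on $Q_3$, $\supp\zeta_1\subset Q_4$, $\zeta_2=1$ near $\overline{B_R}$ and $\supp\zeta_2\subset B_{2R}$. Let $\zeta:=\zeta_1\zeta_2$. By \eqref{cut}, $\nabla(\zeta u)=\Pi_0(s_1+s_2)$ with
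\[
s_1:=(\sigma_0u+iu^*)\zeta_1\nabla\zeta_2,\qquad s_2:=(\sigma_0u+iu^*)\zeta_2\nabla\zeta_1 .
\]
The field $s_1$ is supported in $\Sigma_4\cap(B_{2R}\setminus\overline{B_R})\subset E$. The field $s_2$ is supported in $Y$, so $\|s_2\|\le C\eps$. On $D$ we have $\Pi_0s_1=-\Pi_0s_2$. Hence the field $q$ that Lemma~\ref{le:twin} assigns to $s_1$ satisfies $\|q\|\le C\eps$.

In $B_R$, define a $\sigma_0$-harmonic function $e$ by
\[
\nabla e:=\nabla u-\Pi_0s_1-\Pi_0q=\nabla\big((1-\zeta_1)u\big)+\Pi_0s_2-\Pi_0q .
\]
The set $\overline{B_R}\setminus Q_3$ lies in the interior of $Y$, so $\|\nabla e\|_{B_R}\le C\eps$ by (Q2). We claim that
\begin{equation}\label{rep}
\nabla Tu=\Pi s_1+\nabla Te\quad\text{in }B_{2\rho}.
\end{equation}
Indeed, both sides are gradients of $\sigma$-harmonic functions, and both equal $\nabla u$ in the sector.

{\bf Step 2:} We estimate $\Pi s_1$ on the domain $A:=(B_{2\rho}\setminus\overline{B_{\rho/2}})\setminus\overline{\Sigma_4}$. Let $s'\in L^2(A)$ and $\nabla v=\Pi s'$. Then $v$ is $\sigma$-harmonic in $B_{\rho/2}$ and in $\Sigma_4\cap B_{2R}$. Define $v_0$ in $B_{4t}$ as the transfer of $v$ from $\sigma$ to $\sigma_0$, and put $v_0:=v$ in $\Sigma_4\cap B_{2R}$. The two definitions agree on the overlap. So $v_0$ is $\sigma_0$-harmonic in $Q_4\cap B_{2R}$, and its gradient has norm at most $C\|s'\|$ there. Since $\zeta u$ has compact support in this set,
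\[
\int(s_1+s_2)\cdot\nabla v_0=\int\sigma_0\nabla(\zeta u)\cdot\nabla v_0=0 .
\]
It follows that
\[
\Big|\int s'\cdot\Pi s_1\Big|=\Big|\int s_1\cdot\nabla v\Big|=\Big|\int s_1\cdot\nabla v_0\Big|=\Big|\int s_2\cdot\nabla v_0\Big|\le C\eps\|s'\| .
\]
Thus $\|\Pi s_1\|_A\le C\eps$. By \eqref{rep} and Lemma~\ref{le:transfer}, $\|\nabla Tu\|_A\le C\eps$.

{\bf Step 3:} We apply the argument principle on the circle $|z|=\rho$. The arc $|\arg z|\ge5/6$ of this circle is a compact subset of $A\cap Y$. At its endpoints $TH=H$. By Step 2 and (Q2), $|TH|\le C\eps$ on the arc. Hence $|TF_j-F_j|<|F_j|$ on the arc for large $j$. On the rest of the circle $TF_j=F_j$. So $TF_j$ has the same winding number as $F_j$, which is zero. By (Q1), $TF_j$ has no zeros in $B_\rho$.
\end{proof}

\subsection{The transfer is trivial}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
It remains to show that $\sigma=\sigma_0$ a.e.\ in $B_{r_0}$. Restrict both conductivities to $B_{2R}$ and extend them by $1$ to $\C$. Let $f_c$ and $\eta_c$ be the functions of (AP1) for $\sigma_0$, and put
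\[
\tilde f_c(\cdot,\xi):=Tf_c(\cdot,\xi)\quad\text{in }B_{r_0}.
\]
This function is real-linear in $c$, continuous in $(z,\xi)$ by \eqref{cont}, and equal to $c$ for $\xi=0$. For $c\ne0$ it has no zeros, by Lemma~\ref{le:nozero}. So $\tilde f_c=c\exp\psi_c$ with $\psi_c$ continuous on $B_{r_0}\times\C$ and $\psi_c(\cdot,0)=0$. In the sector, $\psi_c=i\xi z+\eta_c$.

{\bf Step 1:} We show that for every $z\in B_{r_0}$
\begin{equation}\label{asym}
\sup_{|c|=1}|\psi_c(z,\xi)-i\xi z|=o(|\xi|)\qquad\text{as }\xi\to\infty .
\end{equation}
Let $\xi_j\to\infty$ and $|c_j|=1$. The maps $\psi_{c_j}(\cdot,\xi_j)/|\xi_j|$ are quasiregular and uniformly bounded in the sector. By \eqref{cont} and (AP1), their real parts are locally uniformly bounded above. By (Q1), a subsequence of $\varphi_j:=\psi_{c_j}(\cdot,\xi_j)/(i\xi_j)$ converges locally uniformly to a quasiregular map $\varphi$, and $\varphi(z)=z$ in the sector. It suffices to prove that $\varphi$ is holomorphic.

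Otherwise there is a point $z_0$ where $\varphi$ is differentiable and both $\alpha_1:=\partial\varphi(z_0)$ and $\alpha_2:=\db\varphi(z_0)$ are nonzero. Apply (AP1) to $\sigma$, with the parameter $\alpha_1\xi_j$ and the constant $c_j\exp(i\xi_j(\varphi(z_0)-\alpha_1z_0))$. This gives $\sigma$-analytic functions $c_j\exp(i\xi_j\varphi^\sharp_j)$ such that $\varphi^\sharp_j\to\varphi(z_0)+\alpha_1(z-z_0)$ uniformly. The limit of $\varphi_j-\varphi_j^\sharp$ is
\[
\alpha_2\overline{(z-z_0)}+o(|z-z_0|).
\]
So on a fixed small circle about $z_0$, the function $d=i\xi_j(\varphi_j-\varphi_j^\sharp)$ has winding number $-1$ for large $j$. But $d$ is a difference of logarithms of two $\sigma$-analytic functions. By \eqref{logdiff} and Lemma~\ref{le:sim}(i), its winding number is nonnegative. This contradiction proves \eqref{asym}.

{\bf Step 2:} Fix $z\in B_{r_0}$ and $\omega\in\{1,-i\}$. Let $U$ be the function of (AP2) for $\sigma_0$, and let
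\[
\tilde U(\xi):=\re\big(\omega\tilde f_1(z,\xi)\big)+i\re\big(\omega\tilde f_{-i}(z,\xi)\big).
\]
By \eqref{cont} and the Hahn--Banach theorem, the functional $\re(\omega F)\mapsto\re(\omega TF(z))$ is given by a real measure on $\overline{B_{t/2}}$. Integrating (AP2) against this measure shows that $\partial_{\bar\xi}\tilde U=\tau\overline{\tilde U}$ in the sense of distributions.

Next we take logarithms. We have $\re(c\tilde U)=\re(\omega\tilde f_c)$ for all $c$, and $c\mapsto\omega\tilde f_c$ is an invertible real-linear map. Hence
\[
0<\min_{|c|=1}|\tilde f_c|\le|\tilde U|\le\max_{|c|=1}|\tilde f_c| .
\]
The determinant of this map is $1$ for $\xi=0$, so it is positive for all $\xi$. The numbers $\tilde U$ and $\omega\tilde f_1$ have the same real part. If it vanishes, the product of their imaginary parts equals the determinant. So $\tilde U/(\omega\tilde f_1)$ is never a negative real number. Consequently $\tilde U=\omega e^{\tilde\ell}$, where $\tilde\ell$ is continuous, $\tilde\ell(0)=0$ and
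\[
|\tilde\ell(\xi)-i\xi z|\le2\sup_{|c|=1}|\psi_c(z,\xi)-i\xi z|+\pi=o(|\xi|).
\]
The same argument gives $U=\omega e^\ell$, where $\ell$ is continuous on $\C^2$, $\ell(\cdot,0)=0$, and $\sup_{w\in\C}|\ell(w,\xi)-i\xi w|=o(|\xi|)$.

{\bf Step 3:} We conclude as in \cite[Section 8]{AP}. Fix $\xi_0\ne0$, independently of $z$ and $\omega$, such that $\sup_{w,c}|\eta_c(w,\xi_0)|$ is finite. Then $\ell(w,\xi_0)-i\xi_0w$ is bounded in $w$. By Brouwer's theorem, $w\mapsto\ell(w,\xi_0)$ maps $\C$ onto $\C$. Choose $w$ with $\ell(w,\xi_0)=\tilde\ell(\xi_0)$, and let $d(\xi):=\tilde\ell(\xi)-\ell(w,\xi)$. Since $\tilde U$ and $U(w,\cdot)$ solve the same equation,
\[
|\partial_{\bar\xi}d|\le2|\tau||d|,\qquad d(0)=d(\xi_0)=0,\qquad d(\xi)=i\xi(z-w)+o(|\xi|).
\]
If $w\ne z$, then $d$ has winding number $1$ on large circles and at least two zeros. This contradicts Lemma~\ref{le:sim}(i). Hence $w=z$ and $\tilde U(\xi_0)=U(z,\xi_0)$.

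Taking real parts, for both values of $\omega$ and all $z$, we obtain $\tilde f_1(\cdot,\xi_0)=f_1(\cdot,\xi_0)$ in $B_{r_0}$. This nonconstant function $f$ is therefore both $\sigma$-analytic and $\sigma_0$-analytic, so $(\mu-\mu_0)\overline{\partial f}=0$. By (Q1), $\sigma=\sigma_0$ a.e.\ in $B_{r_0}$. This contradicts $0\in\partial E$. Hence $E=\hat O$, which proves (a).
\end{proof}

\section{Conclusions}\label{sec:con}

In two dimensions, the monotonicity test and the residual-based method built on it need no assumption on the sign, the contrast or the regularity of the conductivity change. Bounds for the conductivity and finitely many measurements on one boundary arc suffice to find the outer support up to the pixel partition.

Some questions remain. The numbers $N_0$ and $\delta_0$ depend on the unknown conductivity, and our proof gives no explicit values for them. We have not tested the method numerically. Finally, the proof is specific to the plane, while the definite result of \cite{HM} holds in every dimension. By Remark~\ref{rem:3d}, some hypothesis is necessary in three dimensions. We do not know whether smoothness of $\sigma$ and $\sigma_0$ alone can replace definiteness there.

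\end{document}
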